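# Lattice points in the four-dimensional ball and the totient sum: removing the power of log x

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the error terms in the four-dimensional sphere problem and in the summatory functions of $\sigma(n)$ and $\varphi(n)$ are at most $x(\log\log x)^{2+o(1)}$. The previous bounds contained Walfisz's factor $(\log x)^{2/3}$. The new bounds are optimal apart from the exponent of $\log\log x$. The method also gives cancellation in Kloosterman sums of length $\exp((\log\log q)^{1+\varepsilon})$ to a prime modulus $q$.

## 1. Introduction

Define
$$E_4(x)=\#\{v\in\mathbb Z^4:|v|^2\le x\}-\frac{\pi^2}{2}x^2,$$
$$E_\sigma(x)=\sum_{n\le x}\sigma(n)-\frac{\pi^2}{12}x^2,\qquad E_\varphi(x)=\sum_{n\le x}\varphi(n)-\frac{3}{\pi^2}x^2 .$$
Finding the true size of these error terms is a classical problem. For balls of dimension at least five, the exact order has long been known [6, §2].

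### Previous results

Each of the three error terms is $O(x\log x)$ by an elementary argument. Using Vinogradov's method, Walfisz (see his 1963 book [13]) proved
$$E_4(x),\ E_\sigma(x)\ll x(\log x)^{2/3},\qquad E_\varphi(x)\ll x(\log x)^{2/3}(\log\log x)^{4/3}.$$
Liu [9] replaced $4/3$ by $1/3$, and Suzuki [12] extended Liu's bound to a class of multiplicative functions. To my knowledge, the exponent $2/3$ has not been lowered in any of the three problems.

In the other direction, $E_4$ and $E_\sigma$ are $\Omega_\pm(x\log\log x)$, by Adhikari–Pétermann [1] and Pétermann [11]. Montgomery [10] proved $E_\varphi(x)=\Omega_\pm(x\sqrt{\log\log x})$ and conjectured $E_\varphi(x)\ll x\log\log x$.

### New results

Write $L=\log\log x$ and $\psi(t)=t-\lfloor t\rfloor-\frac12$. The letter $C$ denotes absolute constants.

**Theorem 1.** For $x\ge16$,
$$|E_4(x)|+|E_\sigma(x)|+|E_\varphi(x)|\ll xL^2\exp\big(C\sqrt{\log L}\big).$$

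This settles the question of which power of $\log x$ is needed in these problems: no positive power is. The maximal order of each error term, divided by $x$, lies between two fixed positive powers of $\log\log x$. We do not determine the exact power, so Montgomery's conjecture is proved only up to a factor $L^{1+o(1)}$.

Theorem 1 follows from a general estimate.

**Theorem 2.** Uniformly for multiplicative $g$ with $|g|\le1$, for $x\ge16$ and for $1\le y\le x$,
$$\sum_{d\le y}\frac{g(d)}d\,\psi\Big(\frac xd\Big)\ll L^2\exp\big(C\sqrt{\log L}\big).$$

There is a parallel $2/3$ barrier for short Kloosterman sums. Karatsuba's method [7], refined by Bourgain–Garaev [3] and Korolev [8], gives cancellation for lengths $\exp((\log q)^{2/3+o(1)})$. Write $e(t)=e^{2\pi it}$. A bar denotes the inverse modulo the denominator.

**Theorem 3.** Fix $\varepsilon>0$. As $q\to\infty$ through the primes,
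$$\sum_{d\le D}e\Big(\frac{b\bar d}{q}\Big)=o(D)$$
uniformly for $q\nmid b$ and $\exp((\log\log q)^{1+\varepsilon})\le D<q$.

The exponent $1+\varepsilon$ cannot be replaced by a number below $1$. Indeed, if $D\le\frac12\log q$ and $b$ is the least common multiple of the integers up to $D$, every term is $1+o(1)$.

### The method

The totient error term arises in the treatment of visible lattice points by Baake, Moody and Pleasants [2]. They expand the set into periodic pieces, compute with its rational Fourier spectrum prime by prime, and interpret the set adelically. They need only the elementary error term and do not consider its true size.

Periodic pieces also appear in our treatment of the error term itself. Factor $d=apm$, with $p$ prime, and put $n=\lfloor x/m\rfloor$. The sum over $a$ is a superposition of periodic functions of $n$, and each frequency splits into local components:
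$$\frac n{ap}\equiv\frac{n\bar p}{a}+\frac{n\bar a}{p}\pmod 1. \tag{1}$$
The proof has three steps.

1. Replace the values of $a$ by a random sample with a small common multiple $N$. Fixing $n\bmod N$ then freezes the first component in (1).
2. Show that, even after this conditioning, the distribution of $n\bmod p$ is on average within a factor $\log x$ of uniform, in mean square.
3. Take a moment of order about $\log\log x$, which makes that factor harmless. Evaluate the moment from the rational spectrum.

Step 2 is the collision count behind Gallagher's larger sieve [5]. Reducing congruences between sums of reciprocals to rational equations is Karatsuba's idea [7]. Prime-by-prime Fourier analysis of reciprocals also occurs in Croot's work on unit fractions [4]. No estimate of Weyl or Vinogradov type is used.

## 2. Notation and standard tools

We assume that $x$ is large and put $k=\lceil L\rceil$, so that $(\log x)^{1/k}\le e$. The letters $p,\ell$ denote primes. We write $P^+(a)$ for the largest prime factor of $a$, with $P^+(1)=1$. The symbol $\operatorname{avg}_{p\sim Q}$ denotes the average over the primes in $(Q,2Q]$, of which there are $\asymp Q/\log Q$.

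We use Mertens' estimates and the following three facts.

**Rough numbers.** For $t\ge P\ge2$, the upper bound sieve shows that $O(t/\log P)$ positive integers up to $t$ have no prime factor $\le P$. Hence, for $U,V>0$,
$$\sum_{\substack{U\le m\le Ue^V\\ \ell\mid m\Rightarrow \ell>P}}\frac1m\ll1+\frac V{\log P}. \tag{2}$$

**Moments.** Let $Z_i$ be independent complex random variables of mean zero. Symmetrization and the inequalities of Khintchine and Minkowski give
$$\Big\|\sum_iZ_i\Big\|_{2k}\ll\sqrt k\,\Big(\sum_i\|Z_i\|_{2k}^2\Big)^{1/2}. \tag{3}$$

**The Schwartz–Zippel bound.** Suppose that independent random variables each take any given value with probability at most $\delta$. Then a nonzero multilinear polynomial of degree $J$ in them vanishes with probability at most $J\delta$. To see this, write it as $\xi R_1+R_2$, where $R_1\ne0$ and neither $R_1$ nor $R_2$ involves the variable $\xi$, and induct on the degree.

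## 3. A conditioned larger sieve

**Lemma 4.** Let $\mathcal M$ be a finite set with nonnegative weights $\nu(m)$ of total mass at most $1$. Let $n:\mathcal M\to\mathbb Z\cap[0,x]$ be a map each of whose fibres has mass at most $\delta$. Partition $\mathcal M$ into at most $R$ classes, and let $Q\ge3$ satisfy $QR\delta\le1$.

For each class $\mathcal C$ and prime $p\sim Q$, let $G_{\mathcal C,p}:\mathbb Z/p\mathbb Z\to\mathbb C$ satisfy
$$\frac1p\sum_{r\bmod p}|G_{\mathcal C,p}(r)|^{2k}\le M_p^{2k}.$$
Then
$$\operatorname*{avg}_{p\sim Q}\sum_{\mathcal C}\sum_{m\in\mathcal C}\nu(m)\,|G_{\mathcal C,p}(n(m))|\ll\Big(\operatorname*{avg}_{p\sim Q}M_p^{2k}\Big)^{1/(2k)}.$$

*Proof.* Discard the classes of mass zero. Let $\nu_{\mathcal C}$ be the mass of $\mathcal C$, and let $\lambda_{\mathcal C,p}$ be the distribution of $n(m)\bmod p$ conditional on $m\in\mathcal C$. Put
$$\Gamma_{\mathcal C,p}=p\sum_r\lambda_{\mathcal C,p}(r)^2.$$
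Then $\Gamma_{\mathcal C,p}/p$ is the probability that $p\mid n(m)-n(m')$, for $m,m'$ drawn independently from $\mathcal C$.

This difference is zero with probability at most $\delta/\nu_{\mathcal C}$. Otherwise it has at most $\log x/\log Q$ prime factors exceeding $Q$. Thus $\operatorname{avg}_p\Gamma_{\mathcal C,p}\ll Q\delta/\nu_{\mathcal C}+\log x$, and
$$\operatorname*{avg}_p\sum_{\mathcal C}\nu_{\mathcal C}\Gamma_{\mathcal C,p}\ll QR\delta+\log x\ll\log x.$$

By the inequalities of Jensen and Cauchy–Schwarz,
$$\Big(\sum_r\lambda_{\mathcal C,p}(r)|G_{\mathcal C,p}(r)|\Big)^k\le\sum_r\lambda_{\mathcal C,p}(r)|G_{\mathcal C,p}(r)|^k\le\Gamma_{\mathcal C,p}^{1/2}M_p^k.$$
Let $S$ be the quantity to be bounded. The same two inequalities give
$$S^k\le\operatorname*{avg}_p\sum_{\mathcal C}\nu_{\mathcal C}\Gamma_{\mathcal C,p}^{1/2}M_p^k\ll(\log x)^{1/2}\Big(\operatorname*{avg}_pM_p^{2k}\Big)^{1/2}.$$
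Taking $k$th roots proves the lemma. ∎

## 4. The main estimate

### Layers of primes

Fix $h$ with $L^2\le h\le\log x$. Define an integer $J$ and numbers $Y,P,z$ by
$$\log Y=2^{-J-1}h\in[10k\log h,\ 20k\log h),\qquad \log P=2^{-40}h,$$
$$z=\begin{cases}Y&\text{if }h\le L^{20},\\ L^{30}&\text{if }h>L^{20}.\end{cases}$$
For large $x$ we have $J\ge40$, $2^{J+1}\le h$ and $\log Y\ll L^2$.

We partition the primes in $(z,P]$ into *layers* $I_j$. Each layer has a size limit $B_j$ and a sample size $\kappa_j$.

- For $40\le j\le J$, put
$$I_j=\{\ell:2^{-j-1}h<\log\ell\le2^{-j}h\},\qquad B_j=2^{-j/2}h,\qquad\kappa_j=\lceil2^{j/4}\rceil.$$
- If $h>L^{20}$, there is one further layer:
$$I_0=\{\ell:z<\ell\le Y\},\qquad B_0=\sqrt h,\qquad\kappa_0=\lceil L^5\rceil.$$

Let $\mathcal A_j$ be the set of squarefree $s>1$ that are composed of primes of $I_j$ and satisfy $\log s\le B_j$. Put $H_j=\sum_{s\in\mathcal A_j}1/s$. Since $I_j\subseteq\mathcal A_j$, Mertens' estimates give
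$$\tfrac12\le H_j\le2\quad(j\ge40),\qquad 1\le H_0\ll L^2. \tag{4}$$
Also
$$\sum_j\kappa_jB_j\le2h\sum_{j\ge40}2^{-j/4}+2hL^{-5}\le\frac h{20}. \tag{5}$$

Let $\mathcal A$ be the set of products $a=\prod_ja_j$ with $a_j\in\mathcal A_j\cup\{1\}$. It is closed under taking divisors. By (5), its elements are at most $e^{h/20}$.

**Proposition 5.** Let $\mathcal M,\nu,n$ be as in Lemma 4, with $\delta=e^{-h/2}$. Partition $\mathcal M$ into at most $e^{h/10}$ sets, called cells, and let $L^{20k}\le Q\le P$.

Let $c(m,a,p)$ be complex numbers of modulus at most $1$. Suppose that they depend on $m$ only through its cell, and that they vanish unless $P^+(a)<p$. Then
$$\operatorname*{avg}_{p\sim Q}\sum_m\nu(m)\Big|\sum_{a\in\mathcal A}\frac{c(m,a,p)}a\,\psi\Big(\frac{n(m)}{ap}\Big)\Big|\ll\exp\big(C\sqrt{\log L}\big).$$

*Proof.* **Step 1: sampling.** Discard the layers $j\ge40$ that contain no prime $\le2Q$, since they do not contribute. The remaining layers with $j\ge40$ contain only primes $\le4Q^2$.

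For each remaining layer $j$ and each $1\le i\le\kappa_j$, choose $s_{j,i}\in\mathcal A_j$ independently, with
$$\mathbb P(s_{j,i}=s)=\frac1{sH_j}.$$
Put $w_{j,i}=H_j/\kappa_j$ for $i\geq1$, and $s_{j,0}=w_{j,0}=1$. For a multi-index $\alpha=(\alpha_j)$ with $0\le\alpha_j\le\kappa_j$, set
$$a_\alpha=\prod_js_{j,\alpha_j},\qquad w_\alpha=\prod_jw_{j,\alpha_j}.$$
For any function $\Phi$ supported on products from the remaining layers, independence gives
$$\sum_{a\in\mathcal A}\frac{\Phi(a)}a=\mathbb E\sum_\alpha w_\alpha\Phi(a_\alpha).$$
It therefore suffices to bound $\mathbb ET$, where
$$T=\operatorname*{avg}_{p\sim Q}\sum_m\nu(m)\Big|\sum_\alpha w_\alpha\,c(m,a_\alpha,p)\,\psi\Big(\frac{n(m)}{a_\alpha p}\Big)\Big|.$$

Every $a_\alpha$ divides $N=\prod_{j,i}s_{j,i}$, and $N\le e^{h/20}$ by (5). Since $\log Q\ge L$,
$$W:=\sum_\alpha w_\alpha=\prod_j(1+H_j)\ll L^2\log Q\ll(\log Q)^3. \tag{6}$$

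**Step 2: passing to a complete sum.** Fix the sample. Call complex numbers $c_\alpha$ and real numbers $\beta_\alpha$ *admissible* if $|c_\alpha|\le w_\alpha$, and $c_\alpha=0$ whenever $p\mid a_\alpha$. For a bounded function $F$ of period $1$, define
$$M_p(F)=\sup\bigg(\frac1p\sum_{r\bmod p}\Big|\sum_\alpha c_\alpha F\Big(\beta_\alpha+\frac{r\,\overline{a_\alpha}}p\Big)\Big|^{2k}\bigg)^{1/(2k)}.$$
The supremum is over admissible choices, and terms with $c_\alpha=0$ are omitted.

Partition $\mathcal M$ according to the cell of $m$ and the residue $n(m)\bmod N$. There are $R\le e^{3h/20}$ classes, so $QR\delta\le1$. Within a class, the coefficients $c(m,a_\alpha,p)$ and the first component in (1) are constant. Lemma 4 therefore gives
$$T\ll\Big(\operatorname*{avg}_pM_p(\psi)^{2k}\Big)^{1/(2k)}. \tag{7}$$

**Step 3: the rational spectrum.** Let $f$ be the convolution of $\psi$ with the Fejér kernel of order $K=\lceil Q^2\rceil$. Then
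$$f(t)=\sum_{0<|u|<K}\hat f(u)e(ut),\qquad|\hat f(u)|\le\frac1{|u|},\qquad|f|\le\tfrac12 .$$
The kernel is even, and its mass at distance more than $\eta$ from the integers is $O(1/(K\eta))$. Hence $|f(t)-\psi(t)|\ll1/(K\|t\|)$, where $\|t\|$ is the distance to the nearest integer. The identity $\sum_{r\bmod s}\psi(t+r/s)=\psi(st)$ gives
$$\Big|\frac1s\sum_{r\bmod s}f\Big(t+\frac rs\Big)\Big|\le\frac1s. \tag{8}$$

For real $\beta$, put $\beta'=(\lfloor p\beta\rfloor+\frac12)/p$. For every integer $r$,
$$\psi(\beta+r/p)=\psi(\beta'+r/p)+O(1/Q)=f(\beta'+r/p)+O(1/Q).$$
Together with (6), this shows that
$$M_p(\psi)\le M_p(f)+O(1). \tag{9}$$

Now expand the $2k$th moment in the definition of $M_p(f)$. Let $\eta_i=1$ for $i\le k$ and $\eta_i=-1$ for $i>k$. By orthogonality, the moment equals
$$\sum_\tau A(\tau)\,\mathbf 1\Big[\sum_{i=1}^{2k}\eta_iu_i\,\overline{a_{\alpha^{(i)}}}\equiv0\pmod p\Big]. \tag{10}$$
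Here $\tau=(\alpha^{(i)},u_i)_{i\le2k}$ runs over all tuples with $0<|u_i|<K$. The coefficient $A(\tau)$ is the product of the numbers $c_{\alpha^{(i)}}\hat f(u_i)e(u_i\beta_{\alpha^{(i)}})$, conjugated for $i>k$. Thus
$$|A(\tau)|\le\omega(\tau):=\prod_i\frac{w_{\alpha^{(i)}}}{|u_i|},\qquad\sum_\tau\omega(\tau)\le(CW\log Q)^{2k}\le(\log Q)^{9k}. \tag{11}$$

Write $\alpha=(\iota,\gamma)$, where $\iota=\alpha_0$ and $\gamma=(\alpha_j)_{j\ge40}$. Correspondingly, write
$$a_\alpha=s_{0,\iota}\,b_\gamma,\qquad w_\alpha=w_{0,\iota}\,v_\gamma .$$
If layer $0$ is absent, only $\iota=0$ occurs, with $s_{0,0}=w_{0,0}=1$. The rational frequency of $\tau$ is
$$\rho(\tau)=\sum_i\frac{\eta_iu_i}{a_{\alpha^{(i)}}}=\sum_\gamma\frac{\rho_\gamma(\tau)}{b_\gamma},\qquad\text{where}\quad\rho_\gamma(\tau)=\sum_{i:\,\gamma^{(i)}=\gamma}\frac{\eta_iu_i}{s_{0,\iota^{(i)}}}.$$
Call $\tau$ *balanced* if every $\rho_\gamma(\tau)$ is zero. Among the samples, this property depends only on those in layer $0$.

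A balanced tuple with $A(\tau)\ne0$ satisfies the congruence in (10). Let $\theta_\gamma$ be new independent variables, uniform on $[0,N)$, and put
$$X_\gamma=\sum_\iota c_{\iota,\gamma}\,f\Big(\beta_{\iota,\gamma}+\frac{\theta_\gamma}{s_{0,\iota}}\Big).$$
Since $N\rho_\gamma(\tau)\in\mathbb Z$, orthogonality shows that the balanced tuples contribute exactly $\|\sum_\gamma X_\gamma\|_{2k}^{2k}$. This norm is taken over the $\theta_\gamma$, with the sample fixed.

For any tuple, the congruence in (10) implies that $p$ divides the integer $N\rho(\tau)$. Therefore
$$M_p(f)^{2k}\le\sup\Big\|\sum_\gamma X_\gamma\Big\|_{2k}^{2k}+\Delta_p,\qquad\Delta_p=\sum_{\tau\text{ unbalanced}}\omega(\tau)\,\mathbf 1[p\mid N\rho(\tau)]. \tag{12}$$

**Step 4: unbalanced tuples.** Condition on the samples in layer $0$, and fix an unbalanced $\tau$. Distinct $\gamma$ give distinct monomials $1/b_\gamma$ in the independent variables $1/s_{j,i}$, where $j\ge40$ and $i\ge1$. So $\rho(\tau)$ is a nonzero multilinear polynomial of degree at most $J$ in these variables.

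By (4), each variable takes any given value with probability at most $2/Y$. The Schwartz–Zippel bound gives
$$\mathbb P(\rho(\tau)=0)\le 2J/Y.$$
If $\rho(\tau)\ne0$, then $0<|N\rho(\tau)|\le2kKN\le e^h$. The proportion of primes $p\sim Q$ dividing this integer is $O(h/Q)$.

We have $Y\ge h^{10k}\ge(\log Q)^{10k}$. We also have $Q\ge(\log Q)^{10k}$: this holds at $Q=L^{20k}$, and the ratio of the two sides increases from there. By (11),
$$\mathbb E\operatorname*{avg}_p\Delta_p\ll(\log Q)^{9k}\Big(\frac JY+\frac hQ\Big)\ll\frac h{(\log Q)^k}\le\frac{\log x}{L^L}\le1. \tag{13}$$

**Step 5: balanced tuples.** Put $\Lambda=1$ if layer $0$ is absent or its samples are pairwise coprime. Put $\Lambda=L^2$ otherwise.

A prime $\ell\in I_0$ divides a given sample with probability at most $(1+H_0)/(\ell H_0)\le2/\ell$. So coprimality fails with probability $O(\kappa_0^2/z)=O(L^{-20})$, and
$$\mathbb E\Lambda\ll1. \tag{14}$$

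We claim that, for every sample and every admissible choice,
$$\|X_\gamma\|_{2k}\ll\Lambda v_\gamma. \tag{15}$$
If layer $0$ is absent or $\Lambda=L^2$, this follows from the triangle inequality and (4).

In the remaining case, condition on the fractional part of $\theta_\gamma$. Its integer part is uniform modulo $N$. By the Chinese remainder theorem, the terms of $X_\gamma$ with $\iota\ge1$ are then independent. Each is bounded by $v_\gamma H_0/\kappa_0$. By (8), each has mean at most $v_\gamma H_0/(\kappa_0z)$ in modulus. Applying (3) to the centred terms gives
$$\|X_\gamma\|_{2k}\ll v_\gamma\Big(1+\frac{H_0}z+H_0\sqrt{k/\kappa_0}\Big)\ll v_\gamma .$$
This proves (15).

The $X_\gamma$ are independent and have mean zero. For $0<\epsilon\le1$, (4) gives
$$1\le V:=\sum_\gamma v_\gamma^{1+\epsilon}\le\prod_{j\ge40}\big(1+4\cdot2^{-j\epsilon/4}\big)\le e^{C/\epsilon}.$$
Use the triangle inequality for the indices with $v_\gamma>1/k$, and (3) for the rest. This yields
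$$\Big\|\sum_\gamma X_\gamma\Big\|_{2k}\ll\Lambda\sum_{v_\gamma>1/k}v_\gamma+\Lambda\Big(k\sum_{v_\gamma\le1/k}v_\gamma^2\Big)^{1/2}\ll\Lambda k^\epsilon V.$$
With $\epsilon=(\log L)^{-1/2}$, the right side is $\ll\Lambda\exp(C\sqrt{\log L})$.

Combining this with (7), (9) and (12), we obtain
$$T\ll\Lambda\exp\big(C\sqrt{\log L}\big)+\Big(\operatorname*{avg}_p\Delta_p\Big)^{1/(2k)}.$$
Take expectations, using (13), (14) and $t^{1/(2k)}\le1+t$. This proves the proposition. ∎

## 5. Proof of Theorem 2

**Reductions.** Write $d=sd'$, where $s$ is squarefull and $d'$ is squarefree and coprime to $s$. For fixed $s$, the sum over $d'$ has the original form, with $x/s$ and $y/s$ in place of $x$ and $y$. Since $\sum_s1/s$ converges, we may assume that $g$ is supported on squarefree integers. Bounded $x$ is trivial.

The terms with $\min(d,x/d)<e^{L^2}$ contribute $O(L^2)$. Split the others according to whether $d\le\sqrt x$, and according to the value $h=2^iL^2$ for which
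$$e^h\le\min(d,x/d)<e^{2h}.$$
This produces $O(L)$ intervals $\mathcal D$. Each satisfies
$$\mathcal D\subseteq[D,De^h]\cap[e^h,xe^{-h}]$$
for some $D$. It suffices to prove that
$$S(\mathcal D):=\sum_{d\in\mathcal D}\frac{g(d)}d\,\psi\Big(\frac xd\Big)\ll L\exp\big(C\sqrt{\log L}\big). \tag{16}$$
We use the layers of Section 4 for this value of $h$.

**Factoring $d$.** For squarefree $d$, let $d_j$ be the product of its prime factors in $I_j$. Let $a$ be the product of those $d_j$ that lie in $\mathcal A_j$, and put $m=d/a$. Write $Z(m)=\{j:m_j>1\}$. This gives a bijection between the squarefree $d$ and the pairs $(a,m)$ such that

- $m$ is squarefree, and $\log m_j>B_j$ for all $j\in Z(m)$;
- $a\in\mathcal A$, and $a_j=1$ for all $j\in Z(m)$.

For such pairs, $g(am)=g(a)g(m)$.

Let $\mathcal M$ be the set of $m$ that satisfy the first condition and lie in
$$[De^{-h},De^h]\cap[e^{9h/10},xe^{-h}].$$
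Since $a\le e^{h/20}$, this set contains every $m$ arising from some $d\in\mathcal D$.

**The mass of $\mathcal M$.** Let $U_j$ be the sum of $1/s$ over squarefree $s$ composed of primes of $I_j$ with $\log s>B_j$. Put $t_j=2^{-j}h$ for $j\ge40$, and $t_0=\log Y$. Rankin's trick gives
$$U_j\le e^{-B_j/t_j}\prod_{\ell\in I_j}\Big(1+\frac e\ell\Big).$$
Hence $U_j\ll\exp(-2^{j/2})$ for $j\ge40$. Also $U_0\ll1$, because $B_0/t_0\gg L^8$ and the product is $O(L^6)$.

Once the part of $m$ composed of primes $\le P$ is fixed, (2) bounds the reciprocal sum over the remaining part by $O(1)$. Therefore
$$\sum_{m\in\mathcal M}\frac1m\ll\prod_{\ell\le z}\Big(1+\frac1\ell\Big)\prod_j(1+U_j)\ll\log z.$$
For a suitable absolute constant $C_0\ge1$, the weights $\nu(m)=1/(C_0m\log z)$ thus have total mass at most $1$.

Put $n(m)=\lfloor x/m\rfloor$. A nonempty fibre $n(m)=n_0$ lies in $(x/(n_0+1),x/n_0]$ and has $n_0\ge e^h/2$. Its mass is at most
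$$e^{-9h/10}+\log(1+1/n_0)\le e^{-h/2}.$$

**Cells.** Partition $\mathcal M$ according to $Z(m)$ and $\lfloor\log m\rfloor$. There are at most $h(2h+2)\le e^{h/10}$ cells. Let $m^*$ be a fixed representative of the cell of $m$. We make two replacements in $S(\mathcal D)$.

First, replace the condition $am\in\mathcal D$ by $am^*\in\mathcal D$. This affects only integers $d=am$ within a factor $e$ of an endpoint of $\mathcal D$. Distinct pairs give distinct $d$, so the error is $O(1)$.

Second, replace $\psi(x/(am))$ by $\psi(n(m)/a)$. Since $\lfloor u/a\rfloor=\lfloor\lfloor u\rfloor/a\rfloor$, these differ by at most $1/a$. The total error is $O(\log z)$.

It follows that
$$S(\mathcal D)\ll(\log z)\bigg(1+\sum_m\nu(m)\Big|\sum_{a\in\mathcal A}\frac{c(m,a)}a\,\psi\Big(\frac{n(m)}a\Big)\Big|\bigg), \tag{17}$$
where
$$c(m,a)=g(a)\,\mathbf 1[am^*\in\mathcal D]\,\mathbf 1[a_j=1\text{ for all }j\in Z(m)].$$
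This coefficient depends on $m$ only through its cell.

**Extracting the largest prime.** Put $Q_0=L^{20k}$. The terms with $P^+(a)\le Q_0$ contribute to the inner sum in (17) at most
$$\prod_{z<\ell\le Q_0}\Big(1+\frac1\ell\Big)\ll1+\frac{\log Q_0}{\log z}.$$

Write every other $a$ as $a'p$, with $p=P^+(a)\in(Q_0,P]$ and $a'\in\mathcal A$. Define $c(m,a',p)=c(m,a'p)$ if $a'p\in\mathcal A$ and $P^+(a')<p$, and $c(m,a',p)=0$ otherwise.

By Proposition 5, the primes $p\sim Q$ contribute
$$\ll\frac{\exp(C\sqrt{\log L})}{\log Q}$$
to the sum over $m$ in (17). The sum of $1/\log Q$ over $Q=2^iQ_0\le P$ is $O(\log h)$. Thus
$$S(\mathcal D)\ll\log Q_0+(\log z)(\log h)\exp\big(C\sqrt{\log L}\big).$$

Here $\log Q_0\ll L\log L$. If $h\le L^{20}$, then $\log z\ll L\log L$ and $\log h\ll\log L$. If $h>L^{20}$, then $\log z\ll\log L$ and $\log h\le L$. In both cases (16) follows after increasing $C$. ∎

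## 6. Proof of Theorem 1

We have $\lfloor t\rfloor(\lfloor t\rfloor+1)=t^2-2t\psi(t)+O(1)$. For $|g|\le1$, this gives
$$\sum_{n\le x}\sum_{d\mid n}g(d)\frac nd=\frac{x^2}2\sum_{d=1}^\infty\frac{g(d)}{d^2}-x\sum_{d\le x}\frac{g(d)}d\,\psi\Big(\frac xd\Big)+O(x).$$
Theorem 2 with $g=1$ bounds $E_\sigma$, and with $g=\mu$ it bounds $E_\varphi$.

By Jacobi's theorem, an integer $n\ge1$ has $8\sigma(n)-32\sigma(n/4)$ representations as a sum of four squares, where $\sigma(n/4)=0$ if $4\nmid n$. Hence
$$E_4(x)=1+8E_\sigma(x)-32E_\sigma(x/4),$$
which gives the bound for $E_4$. ∎

## 7. Proof of Theorem 3

Take $x=q$, so that $L=\log\log q$. We may assume $\varepsilon<1$.

**Reduction to three variables.** Let $\mathcal P_1$ be the set of primes in $(A_0,A_1]$ and $\mathcal P_2$ the set of primes in $(Q_0,Q_1]$, where
$$A_0=L^{10},\quad\log A_1\asymp(\log L)^2,\quad\log Q_0=L^{1+\varepsilon/4},\quad\log Q_1\asymp L^{1+\varepsilon/2}.$$
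Choose $A_1/A_0$ and $Q_1/Q_0$ to be powers of $2$. The two sets are disjoint, and both sums $\mathcal H_i=\sum_{p\in\mathcal P_i}1/p$ tend to infinity.

Let $\omega_i(d)$ count the primes of $\mathcal P_i$ dividing $d$. The Turán–Kubilius inequality gives $\sum_{d\le D}(\omega_i(d)-\mathcal H_i)^2\ll D\mathcal H_i$. By Cauchy–Schwarz,
$$\sum_{d\le D}\Big|\frac{\omega_1(d)\omega_2(d)}{\mathcal H_1\mathcal H_2}-1\Big|=o(D).$$
So it suffices to prove that
$$\sum_{\substack{\ell pm\le D\\ \ell\in\mathcal P_1,\ p\in\mathcal P_2}}e\Big(\frac{b\,\overline{\ell pm}}q\Big)=o(D\mathcal H_1\mathcal H_2).$$

Split this sum into dyadic ranges $\ell\sim A$ and $p\sim Q$. Put $M=D/(AQ)$, so that $\log M\ge\frac12L^{1+\varepsilon}$. Divide $(0,M]$ into $k$ equal intervals, which serve as cells.

In the condition $\ell pm\le D$, replace $m$ by a representative of its cell. For each pair $(\ell,p)$, this changes $O(M/k)$ terms. It is now enough to show, uniformly in $A$ and $Q$, that
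$$\operatorname*{avg}_{p\sim Q}\frac1M\sum_{m\le M}\Big|\operatorname*{avg}_{\ell\sim A}c(m,\ell,p)\,e\Big(\frac{n(m)\,\overline{\ell p}}q\Big)\Big|=o(1). \tag{18}$$
Here $|c|\le1$, and $c$ depends on $m$ only through its cell. The integer $n(m)\in[1,q)$ is the residue of $b\bar m$ modulo $q$. The values $n(m)$ are distinct.

**Sampling.** Put $\kappa=\lceil L\log L\rceil$. By averaging over subsets, it suffices to prove (18) with $\ell$ averaged over an arbitrary set $\mathcal S$ of $\kappa$ primes in $(A,2A]$. Their product $N$ satisfies $\log N\ll L(\log L)^3$.

For $1\le n<q$, reciprocity and (1) give
$$e\Big(\frac{n\,\overline{\ell p}}q\Big)=e\Big(-\frac{n\,\overline{qp}}\ell\Big)\,e\Big(-\frac{n\,\overline{q\ell}}p\Big)+O(1/Q).$$
Partition the $m$ by cell and by $n(m)\bmod N$. The first factor on the right is constant on each class. Since $QkN/M\le1$, Lemma 4 applies with $\nu(m)=\delta=1/M$. By orthogonality, we may take
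$$M_p^{2k}=\mathbb P(p\mid N\rho),\qquad\rho=\sum_{i=1}^k\frac1{\ell_i}-\sum_{i=k+1}^{2k}\frac1{\ell_i},$$
where the $\ell_i$ are independent and uniform on $\mathcal S$.

**The moment.** Every prime in $\mathcal S$ exceeds $2k$. So $\rho=0$ forces the two multisets of primes to coincide, which has probability at most $(k/\kappa)^k$.

If $\rho\ne0$, then $0<|N\rho|\le2kN$. This integer is divisible by a proportion $O(L^2/Q)$ of the primes $p\sim Q$.

The left side of (18) is therefore
$$\ll\Big(\frac k\kappa\Big)^{1/2}+\Big(\frac{L^2}Q\Big)^{1/(2k)}+\frac1Q=o(1).$$
This proves Theorem 3. ∎

## 8. What remains open

The argument obtains cancellation from three factors $a,p,m$. It obtains none from integers $d$ with only two prime factors, and the sum of $1/d$ over these has order $L^2$. Lowering the exponent $2$ in Theorem 1 to the conjectural value $1$ would require a further idea.
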